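\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ov}{\overline}

\begin{document}

\title{The sharp existence threshold for the three-dimensional Brezis--Nirenberg problem in symmetric convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a bounded domain of $\R^3$, the Dirichlet problem for $-\Delta u=\lambda u+u^5$ has a positive solution if $\lambda^*<\lambda<\lambda_1$, where $\lambda^*$ is the first value of $\lambda$ for which the Robin function of $-\Delta-\lambda$ has a zero. A conjecture attributed to McLeod predicts that $\lambda^*$ is the exact threshold for existence in star-shaped domains, as Brezis and Nirenberg showed for the ball. We prove the conjecture for all centrally symmetric convex domains, and more generally for all convex domains whose symmetries fix only one point. We disprove it for star-shaped domains, where solutions can exist at an arbitrarily small fraction of $\lambda^*$. In an arbitrary convex domain there is no solution for $\lambda\le\lambda^*/32$. The non-existence results combine a Pohozaev identity in integral form with a sharp pointwise inequality for the Green function, and they also apply to Hardy--Sobolev type systems.
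\end{abstract}

{\small\noindent{\bf Keywords:}\, Brezis--Nirenberg problem; Pohozaev identity; integral equations; Robin function; heat kernel; convex domains.}

\section{Introduction and the main results}

The subject of this paper is the Brezis--Nirenberg problem
\begin{equation}\label{bn}
\left\{\begin{array}{ll}
-\Delta u=\lambda u+u^5,\quad u>0 & \text{ in }\Omega,\\
u=0 & \text{ on }\partial\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^3$ is a bounded Lipschitz domain. Testing with the first Dirichlet eigenfunction shows that a solution can exist only if $\lambda$ is less than the first eigenvalue $\lambda_1$. In that range, \eqref{bn} is equivalent to the integral equation
\begin{equation}\label{ie}
u(x)=\int_\Omega G_\lambda(x,y)u(y)^5\,dy,\qquad u>0,
\end{equation}
where $G_\lambda$ is the Dirichlet Green function of $-\Delta-\lambda$. The Robin function $\phi_\lambda$ and its minimum are defined by
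\[
4\pi G_\lambda(x,y)=\frac{1}{|x-y|}-\phi_\lambda(x)+o(1)\ \text{ as }y\to x,
\qquad \kappa(\lambda)=\min_{\Omega}\phi_\lambda .
\]
The function $\kappa$ is strictly decreasing and has exactly one zero $\lambda^*=\lambda^*(\Omega)$, which lies in $(0,\lambda_1)$. We ask whether this number, which comes from a linear problem, separates existence from non-existence in \eqref{bn}.

The question goes back to Brezis and Nirenberg \cite{BN83}. They proved that in a ball, where $\lambda^*=\lambda_1/4$, problem \eqref{bn} is solvable if and only if $\lambda^*<\lambda<\lambda_1$. The existence part holds in every domain, by a test function argument of Schoen's type \cite{Brezis86,Schoen84}. Hence
\[
\lambda^{**}:=\inf\{\lambda:\ \eqref{bn}\text{ has a solution}\}\le\lambda^* .
\]
The non-existence part needs a geometric hypothesis, since an annulus carries radial solutions for all $\lambda<\lambda_1$. For smooth strictly star-shaped domains it was shown in \cite{BN83} that $\lambda^{**}>0$, and it has long been expected that in fact
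\begin{equation}\label{conj}
\lambda^{**}=\lambda^* .
\end{equation}
Budd and Humphries \cite{BH03} attribute this conjecture to McLeod and support it with computations in cuboids and cylinders. Gazzola and Grunau \cite{GG00} describe the two thresholds as ``presumably the same''.

Let us review what has been proved. Let $S$ be the best Sobolev constant and
\[
S_\lambda=\inf_{u\in H^1_0(\Omega)\setminus\{0\}}\frac{\int_\Omega(|\nabla u|^2-\lambda u^2)\,dx}{\|u\|_6^2}.
\]
Answering questions of Brezis \cite{Brezis86}, Druet \cite{Druet02} showed for smooth domains and $\lambda<\lambda_1$ that $S_\lambda$ is attained if and only if $\lambda>\lambda^*$; see also \cite{Esposito04}. This settles the matter for minimizers, but it does not exclude solutions of higher energy. Druet and Laurain \cite{DL10} extended the non-existence result for small $\lambda$ to small variable potentials. Solutions that blow up at one or several points are constructed and analyzed in \cite{DDM04,FKK24,KL22,MS18}. To our knowledge, however, the ball is the only domain for which \eqref{conj} has been established. The proof in \cite{BN83} uses the radial symmetry of solutions \cite{GNN79} to reduce the problem to an ordinary differential equation.

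Our starting point is the method used by Villavert \cite{Villavert15} for Hardy--Sobolev type systems in $\R^n$: one passes to the integral equations and derives a Pohozaev identity by differentiating them under dilations. Earlier identities of this kind appear in \cite{CDM08,Xu07}. The Riesz kernel in those works is homogeneous, whereas $G_\lambda$ is not. The advantage of the integral form \eqref{ie} is that its kernel is tested only against positive functions. It is therefore enough to know the pointwise sign of the defect of homogeneity
\[
(X+1)G_\lambda(x,y),\qquad\text{where } X=x\cdot\nabla_x+y\cdot\nabla_y .
\]

We say that $\Omega$ \emph{has a center} if exactly one point is fixed by all the isometries of $\R^3$ that map $\Omega$ onto itself. This point is then the centroid. Every centrally symmetric domain has a center, for example a box, an ellipsoid or a circular cylinder. So does the regular tetrahedron. Our first theorem gives the required information on the kernel.

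\begin{theorem}\label{theorem1}
Let $\Omega\subset\R^3$ be a bounded convex domain with centroid at the origin, let $\lambda<\lambda_1$ and write $\kappa=\kappa(\lambda)$. The following hold for all $x\ne y$ in $\Omega$.
\begin{enumerate}[(i)]
\item $\displaystyle G_\lambda(x,y)\le \frac{e^{-\kappa|x-y|}}{4\pi|x-y|}$.
\item If $\Omega$ has a center, then
\[
(X+1)G_\lambda(x,y)\le-\kappa\,|x-y|\,G_\lambda(x,y).
\]
\item If $\kappa>0$ and $\kappa^2\ge3\lambda$, then $(X+1)G_\lambda(x,y)\le0$, whether or not $\Omega$ has a center.
\end{enumerate}
\end{theorem}

Since $\kappa(\lambda)\ge0$ exactly when $\lambda\le\lambda^*$, part (ii) leads to our main result. It proves \eqref{conj} and also decides the endpoint.

\begin{theorem}\label{theorem2}
Let $\Omega\subset\R^3$ be a bounded convex domain that has a center. Then \eqref{bn} has a solution if and only if
\[
\lambda^*<\lambda<\lambda_1 .
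\]
\end{theorem}

\begin{remark}
Solutions are understood in the weak sense and belong to $H^1_0(\Omega)\cap L^\infty(\Omega)$. For \eqref{bn} this class contains the solutions in $C^2(\Omega)\cap C(\ov\Omega)$ and, by the Brezis--Kato argument \cite{BK79}, all solutions in $H^1_0(\Omega)$. We assume nothing about their energy, Morse index or symmetry, and $\partial\Omega$ need not be smooth.
\end{remark}

For the cuboids studied numerically in \cite{BH03}, the criterion is explicit.

\begin{corollary}\label{corollary1}
Let $\Omega$ be a box with sides $L_1,L_2,L_3$. Then \eqref{bn} has a solution if and only if $\lambda<\pi^2(L_1^{-2}+L_2^{-2}+L_3^{-2})$ and
\[
\int_0^\infty\Bigg(e^{\lambda t}\prod_{i=1}^3\sum_{j\in\mathbb Z}(-1)^je^{-j^2L_i^2/(4t)}-1\Bigg)\frac{dt}{t^{3/2}}>0 .
\]
\end{corollary}

The last two results describe what happens when a hypothesis of Theorem \ref{theorem2} is dropped. Without symmetry, the two thresholds remain comparable, uniformly over all convex domains. Without convexity they do not, and so the conjecture is false for star-shaped domains in general.

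\begin{theorem}\label{theorem3}
Let $\Omega\subset\R^3$ be any bounded convex domain. Then \eqref{bn} has no solution for $\lambda\le\lambda^*/32$.
\end{theorem}

\begin{theorem}\label{theorem4}
For every $\eta>0$ there is a smooth, bounded, centrally symmetric and strictly star-shaped domain $\Omega\subset\R^3$ in which \eqref{bn} has a solution for some $\lambda\in(0,\eta\lambda^*(\Omega))$.
\end{theorem}

\begin{remark}
We do not know whether \eqref{conj} holds in every convex domain without a center. Symmetry enters our argument only in Lemma \ref{convex}(b), where it keeps the maximum point of the diagonal of the heat kernel from moving in time.
\end{remark}

Section \ref{section2} contains the proof of Theorem \ref{theorem1}. The main step is a submultiplicativity property of the heat kernel of a convex domain, Lemma \ref{submult}. Its proof combines the log-concavity theory of Pr\'ekopa \cite{Prekopa73} and Brascamp and Lieb \cite{BL76} with a maximum principle on $\Omega\times\Omega$, a device familiar from, for instance, \cite{AC11}. In Section \ref{section3} we prove a non-existence theorem for critical and supercritical Hardy--Sobolev type systems, and deduce Theorem \ref{theorem2} and Corollary \ref{corollary1}. Theorems \ref{theorem3} and \ref{theorem4} are proved in Section \ref{section4}.

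\begin{remark}
The letters $c$ and $C$ denote positive constants whose values are unimportant. Functions in $H^1_0(\Omega)$ are extended by zero to $\R^3$, and $B_r$ is the ball of radius $r$ about the origin.
\end{remark}

\section{Some preliminaries and the proof of Theorem \ref{theorem1}}\label{section2}

We shall write $4\pi|x-y|G_\lambda(x,y)$ as an average over time of the normalized heat kernel. The averaging measures form a convolution semigroup in the distance $|x-y|$. Together with submultiplicativity in time, this carries the sign of the Robin function from distance zero to all distances.

\subsection{Preliminaries}

Let $\Omega$ be a bounded Lipschitz domain and $\lambda<\lambda_1$. We recall some standard facts. The Dirichlet heat kernel $P_t(x,y)$ is symmetric, smooth and positive for $t>0$ and $x,y\in\Omega$. It is continuous on $(0,\infty)\times\ov\Omega\times\ov\Omega$ and vanishes when $x$ or $y$ lies on $\partial\Omega$. Moreover, $P_t\le Ce^{-\lambda_1t}$ for $t\ge1$, and
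\begin{equation}\label{resolvent}
G_\lambda(x,y)=\int_0^\infty e^{\lambda t}P_t(x,y)\,dt .
\end{equation}
Define $Q_t$ by
\begin{equation}\label{defQ}
P_t(x,y)=(4\pi t)^{-3/2}e^{-|x-y|^2/(4t)}\,Q_t(x,y).
\end{equation}
If $b$ is a standard Brownian bridge in $\R^3$ with $b(0)=b(1)=0$, then
\begin{equation}\label{bridge}
Q_t(x,y)=\mathbb P\Big\{(1-s)x+sy+\sqrt{2t}\,b(s)\in\Omega\ \text{ for all }s\in[0,1]\Big\}.
\end{equation}
Thus $0\le Q_t\le1$, and $e^{\lambda t}Q_t$ decays exponentially as $t\to\infty$, uniformly in $x$ and $y$. In particular,
\begin{equation}\label{lower}
-C\min\{t,1\}\le 1-e^{\lambda t}Q_t(x,y)\le 1 .
\end{equation}

For $r>0$ let
\[
k_r(t)=\frac{r}{\sqrt{4\pi}}\,t^{-3/2}e^{-r^2/(4t)},\qquad t>0 .
\]
This is the probability density with Laplace transform $\xi\mapsto e^{-r\sqrt\xi}$, so $k_r*k_h=k_{r+h}$. We set
\[
\Psi(r,x,y)=\int_0^\infty k_r(t)\,e^{\lambda t}Q_t(x,y)\,dt ,
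\]
where $r$ is a variable independent of $x$ and $y$. By \eqref{resolvent} and \eqref{defQ},
\begin{equation}\label{GPsi}
4\pi|x-y|\,G_\lambda(x,y)=\Psi(|x-y|,x,y).
\end{equation}
We also have
\begin{equation}\label{quotient}
\frac{1-\Psi(r,x,y)}{r}=\frac1{\sqrt{4\pi}}\int_0^\infty e^{-r^2/(4t)}\big(1-e^{\lambda t}Q_t(x,y)\big)\frac{dt}{t^{3/2}} .
\end{equation}
If $x$ and $y$ are close to a point $z\in\Omega$, then \eqref{bridge} gives $1-Q_t(x,y)\le Ce^{-c/t}$. Hence $|x-y|^{-1}-4\pi G_\lambda(x,y)$ extends continuously to the diagonal, and
\begin{equation}\label{robin}
\phi_\lambda(z)=\frac1{\sqrt{4\pi}}\int_0^\infty\big(1-e^{\lambda t}Q_t(z,z)\big)\frac{dt}{t^{3/2}} .
\end{equation}
This formula assigns to $\phi_\lambda$ the value $+\infty$ on $\partial\Omega$. By \eqref{lower} and Fatou's lemma, $\phi_\lambda$ is then lower semicontinuous on $\ov\Omega$, so it attains its minimum in $\Omega$. For fixed $z\in\Omega$, the function $\lambda\mapsto\phi_\lambda(z)$ is concave, strictly decreasing and positive for $\lambda\le0$. It tends to $-\infty$ as $\lambda\to\lambda_1$, because $P_t(z,z)\ge ce^{-\lambda_1t}$. The function $\kappa$ inherits these properties, which justifies the definition of $\lambda^*$.

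The following existence result is known \cite{Brezis86,Schoen84}. We include a short proof that needs no smoothness of the boundary.

\begin{lemma}\label{existence}
If $\lambda^*<\lambda<\lambda_1$, then $0<S_\lambda<S$ and \eqref{bn} has a solution.
\end{lemma}

\begin{proof}
We have $S_\lambda>0$ since $\lambda<\lambda_1$. By duality, $1/S_\lambda$ is the best constant in
\begin{equation}\label{dual}
\int_\Omega\int_\Omega G_\lambda(x,y)f(x)g(y)\,dxdy\le S_\lambda^{-1}\|f\|_{6/5}\|g\|_{6/5}.
\end{equation}
Let $\Gamma(x)=1/(4\pi|x|)$ and $U(x)=(1+|x|^2)^{-1/2}$. The function $f=U^5$ satisfies $\Gamma*f=U/3$ and $\int f\,(\Gamma*f)=S^{-1}\|f\|_{6/5}^2$. After a translation we may assume $\phi_\lambda(0)<0$. Then $G_\lambda(x,y)\ge\Gamma(x-y)+c$ on $B_\rho\times B_\rho$ for some $\rho>0$. Let $f_\epsilon(x)=\epsilon^{-5/2}f(x/\epsilon)$ in $B_\rho$ and $f_\epsilon=0$ elsewhere. Since $\int_{|x|>\rho/\epsilon}U^6=O(\epsilon^3)$ and $\int f_\epsilon\ge c\sqrt\epsilon$, we get
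\[
\int_\Omega\int_\Omega G_\lambda(x,y) f_\epsilon(x)f_\epsilon(y)\,dxdy\ge S^{-1}\|f\|^2_{6/5}-C\epsilon^3+c\epsilon>S^{-1}\|f_\epsilon\|_{6/5}^2
\]
for small $\epsilon$. Thus $S_\lambda<S$. This strict inequality implies that $S_\lambda$ is attained \cite[Lemma 1.2]{BN83}, and a multiple of a non-negative minimizer solves \eqref{bn}.
\end{proof}

For the rest of this section $\Omega$ is convex. On $\Omega\times\Omega$ we use the vector fields
\[
W=(x-y)\cdot(\nabla_x-\nabla_y),\qquad X_a=(x-a)\cdot\nabla_x+(y-a)\cdot\nabla_y\quad(a\in\R^3),
\]
so that $X=X_0$.

\begin{lemma}\label{convex}
For each $t>0$ the following hold in $\Omega\times\Omega$.
\begin{enumerate}[(a)]
\item $Q_t(x,y)\le Q_t\big(\frac{x+y}2,\frac{x+y}2\big)$ and $WQ_t\le0$.
\item If $a\in\Omega$ is a maximum point of $z\mapsto Q_t(z,z)$, then $X_aQ_t\le0$. If $\Omega$ has a center, then the center is such a maximum point.
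\item $X_aQ_t\le-2t\,\partial_tQ_t$ for every $a\in\ov\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $Q_t$ is log-concave on $\Omega\times\Omega$; this is the argument of \cite{BL76}. Replace $\Omega$ in \eqref{bridge} by a compact convex subset, and impose the condition at finitely many times only. The resulting condition is convex in $(x,y,b)$ and the law of $b$ is Gaussian, so the probability is log-concave in $(x,y)$ by Pr\'ekopa's theorem on marginals \cite{Prekopa73}. Now let the set of times become dense, and then let the compact sets exhaust $\Omega$.

(a) Put $z=(x+y)/2$ and $d=(x-y)/2$. The function $s\mapsto Q_t(z+sd,z-sd)$ is even and log-concave on $[-1,1]$, so it is non-increasing on $[0,1]$. Its derivative at $s=1$ is $\frac12WQ_t(x,y)$.

(b) By (a), the point $(a,a)$ maximizes $Q_t$ on $\Omega\times\Omega$. A log-concave function is non-increasing along rays from a maximum point, so $X_aQ_t\le0$. The maximum points of $z\mapsto Q_t(z,z)$ form a non-empty compact convex subset of $\Omega$ that is invariant under the symmetries of $\Omega$. The centroid of this set, taken in its affine hull, belongs to the set and is fixed by all these symmetries. It is therefore the center, if there is one.

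(c) For $0<\theta\le1$ the map $z\mapsto a+\theta(z-a)$ sends $\Omega$ into itself. Applying it to the path in \eqref{bridge} gives
\[
Q_{\theta^2t}\big(a+\theta(x-a),\,a+\theta(y-a)\big)\ge Q_t(x,y).
\]
Hence the derivative of the left side at $\theta=1$ is non-positive.
\end{proof}

\begin{lemma}[Submultiplicativity]\label{submult}
Let $\omega\ge0$ be a continuous function on $(0,\infty)$ such that
\[
M:=\sup_{z\in\Omega}\int_0^\infty\omega(s)Q_s(z,z)\,ds<\infty .
\]
Then, for all $t>0$ and $x,y\in\Omega$,
\begin{equation}\label{sub}
\int_0^\infty\omega(s)Q_{t+s}(x,y)\,ds\le M\,Q_t(x,y).
\end{equation}
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $\omega$ has compact support in $(0,\infty)$. Denote the left side of \eqref{sub} by $w(t,x,y)$.

\medskip
\noindent{\bf Step 1.} We show that $w$ is a subsolution of an equation satisfied by $Q$. Inserting \eqref{defQ} into $\partial_tP=\Delta_xP=\Delta_yP$ gives
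\[
\partial_tQ=\Delta_xQ-\frac{x-y}{t}\cdot\nabla_xQ=\Delta_yQ+\frac{x-y}{t}\cdot\nabla_yQ .
\]
The average of these two equations is $\mathcal LQ=0$, where
\[
\mathcal L=\partial_t-\frac12(\Delta_x+\Delta_y)+\frac1{2t}W .
\]
For fixed $s>0$, Lemma \ref{convex}(a) shows that the function $(t,x,y)\mapsto Q_{t+s}(x,y)$ satisfies
\[
\mathcal L\,Q_{t+s}=\Big(\frac1{2t}-\frac1{2(t+s)}\Big)WQ_{t+s}\le0 .
\]
Therefore $\mathcal Lw\le0$ in $(0,\infty)\times\Omega\times\Omega$.

\medskip
\noindent{\bf Step 2.} We compare $w$ with $MQ$. Fix $T>0$ and let $K=[0,T]\times\ov\Omega\times\ov\Omega$. The function $w$ is continuous on $K$ and vanishes when $x$ or $y$ lies on $\partial\Omega$. By Lemma \ref{convex}(a) we also have $w(0,x,y)\le M$.

Set $Q_0=1$ in $\Omega\times\Omega$ and $Q_0=0$ on its boundary. By \eqref{bridge} and convexity, $Q_t\to1$ locally uniformly in $\Omega\times\Omega$ as $t\to0$. Since $Q\ge0$, the extended function $Q$ is lower semicontinuous on $K$. Thus, for $\epsilon>0$,
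\[
Z=w-MQ-\epsilon t
\]
attains its maximum on $K$. We have $Z\le0$ if $t=0$ or if $x$ or $y$ lies on $\partial\Omega$. A positive maximum would therefore be attained at a point with $t>0$ and $x,y\in\Omega$, where $\mathcal LZ\ge0$. This contradicts $\mathcal LZ\le-\epsilon$. Hence $Z\le0$, and \eqref{sub} follows as $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{decay}
For all $r>0$ and $x,y\in\Omega$,
\begin{equation}\label{Psi decay}
\partial_r\Psi(r,x,y)\le-\kappa(\lambda)\,\Psi(r,x,y).
\end{equation}
\end{lemma}

\begin{proof}
For $h>0$ let $M(h)=\max_{z\in\ov\Omega}\Psi(h,z,z)$. We use $k_{r+h}=k_r*k_h$ and apply Lemma \ref{submult} with $\omega(s)=k_h(s)e^{\lambda s}$. This gives
\begin{align}\label{semigroup}
\Psi(r+h,x,y)&=\int_0^\infty k_r(t)e^{\lambda t}\int_0^\infty k_h(s)e^{\lambda s}Q_{t+s}(x,y)\,ds\,dt\notag\\
&\le M(h)\,\Psi(r,x,y).
\end{align}
Let $h_j\to0$ and let $z_j$ be a point where the maximum $M(h_j)$ is attained. Along a subsequence, $z_j\to z\in\ov\Omega$. By \eqref{lower} we may apply Fatou's lemma in \eqref{quotient}, and along this subsequence we obtain
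\[
\liminf_{j\to\infty}\frac{1-M(h_j)}{h_j}\ge\phi_\lambda(z)\ge\kappa(\lambda).
\]
Since the sequence was arbitrary, $M(h)\le1-\kappa(\lambda)h+o(h)$. Inserting this in \eqref{semigroup} and letting $h\to0$ proves \eqref{Psi decay}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem1}}

(i) The function $t\mapsto e^{\lambda t}Q_t(x,y)$ is bounded and tends to $1$ as $t\to0$. Hence $\Psi(r,x,y)\to1$ as $r\to0$, and Lemma \ref{decay} gives $\Psi(r,x,y)\le e^{-\kappa r}$. Now use \eqref{GPsi}.

\medskip
For the other two parts, fix $x\ne y$ and put $r=|x-y|$. By interior estimates for the heat equation, $P_t$ and its first derivatives are bounded by $Ce^{-\lambda_1t}$ near $(x,y)$ for all $t>0$. We may therefore differentiate \eqref{resolvent} under the integral sign. Since $X|x-y|=|x-y|$, formula \eqref{GPsi} gives
\begin{equation}\label{defect}
4\pi r\,(X+1)G_\lambda(x,y)=r\,\partial_r\Psi(r,x,y)+\int_0^\infty k_r(t)e^{\lambda t}\,XQ_t(x,y)\,dt .
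\end{equation}

(ii) The center is the origin, so $XQ_t\le0$ for every $t$ by Lemma \ref{convex}(b). By \eqref{defect}, \eqref{Psi decay} and \eqref{GPsi},
\[
4\pi(X+1)G_\lambda\le\partial_r\Psi\le-\kappa\Psi=-4\pi\kappa r\,G_\lambda .
\]

(iii) Fix $t$ and let $a$ be a maximum point of $z\mapsto Q_t(z,z)$. By Minkowski's theorem (see \cite{BF87}), a convex body $K\subset\R^3$ with centroid at the origin contains $-\frac13K$. Hence $-a/3\in\ov\Omega$. Since $X=\frac14X_a+\frac34X_{-a/3}$, parts (b) and (c) of Lemma \ref{convex} give
\[
XQ_t\le\tfrac34\,(-2t\,\partial_tQ_t).
\]
A direct computation shows that
\[
\partial_t(2tk_r)=-r\,\partial_rk_r,\qquad 2tk_r(t)=r\int_r^\infty k_\rho(t)\,d\rho .
\]
Integrating by parts in $t$, with no boundary terms, we find
\[
\int_0^\infty k_r(t)e^{\lambda t}(-2t\,\partial_tQ_t)\,dt=-r\,\partial_r\Psi(r,x,y)+\lambda r\int_r^\infty\Psi(\rho,x,y)\,d\rho .
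\]
Together with \eqref{defect}, this yields
\begin{equation}\label{general}
16\pi(X+1)G_\lambda(x,y)\le\partial_r\Psi(r,x,y)+3\lambda\int_r^\infty\Psi(\rho,x,y)\,d\rho .
\end{equation}
If $\lambda\le0$, the right side is negative by \eqref{Psi decay}. If $\lambda>0$, then \eqref{Psi decay} bounds the last integral by $\Psi(r,x,y)/\kappa$. The right side of \eqref{general} is then at most $(3\lambda/\kappa-\kappa)\Psi\le0$. \qed

\section{Proof of Theorem \ref{theorem2}}\label{section3}

The Pohozaev argument applies equally well to the system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
-\Delta u=\lambda u+|x|^{-\sigma_1}v^q & \text{ in }\Omega,\\
-\Delta v=\lambda v+|x|^{-\sigma_2}u^p & \text{ in }\Omega,\\
u=v=0 & \text{ on }\partial\Omega,
\end{array}\right.
\end{equation}
so we carry it out in this generality.

\begin{theorem}\label{non-existence}
Let $\Omega\subset\R^3$ be a bounded convex domain with centroid at the origin, and let $\lambda\le\lambda^*$. Assume that $\Omega$ has a center or that $\kappa(\lambda)^2\ge3\lambda$. If $p,q\ge1$, $\sigma_1,\sigma_2\in(-\infty,2)$ and
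\begin{equation}\label{hyperbola}
\frac{3-\sigma_1}{q+1}+\frac{3-\sigma_2}{p+1}\le1,
\end{equation}
then \eqref{sys} has no positive solution with $u,v\in H^1_0(\Omega)\cap L^\infty(\Omega)$.
\end{theorem}

\begin{proof}
Suppose $(u,v)$ is such a solution, and set $f=|x|^{-\sigma_2}u^p$ and $g=|x|^{-\sigma_1}v^q$. These functions belong to $L^{6/5}(\R^3)$, and
\begin{equation}\label{sys ie}
u(x)=\int_\Omega G_\lambda(x,y)g(y)\,dy,\qquad v(x)=\int_\Omega G_\lambda(x,y)f(y)\,dy .
\end{equation}
For $0<\theta\le1$ define
\begin{align}
E(\theta)&=\int_\Omega\int_\Omega\theta\,G_\lambda(\theta x,\theta y)f(x)g(y)\,dxdy\label{E1}\\
&=\theta^{-5}\int_\Omega\int_\Omega G_\lambda(x,y)f(x/\theta)g(y/\theta)\,dxdy .\label{E2}
\end{align}
By \eqref{sys ie}, $E(1)=\int fu=\int gv\in(0,\infty)$. We examine the left derivative of $E$ at $\theta=1$ using each of the two expressions.

\medskip
\noindent{\bf Step 1.} We derive the Pohozaev identity from \eqref{E2}. We have
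\[
x\cdot\nabla f=-\sigma_2f+p|x|^{-\sigma_2}u^{p-1}\,x\cdot\nabla u\in L^{6/5}(\R^3),
\]
because $|x|^{1-\sigma_2}\in L^3(\Omega)$ and $\nabla u\in L^2$. Since $f$ is locally absolutely continuous on almost every open ray from the origin,
\[
f(x/\theta)-f(x)=\int_\theta^1(x\cdot\nabla f)(x/s)\,\frac{ds}{s}.
\]
Dilations act continuously on $L^{6/5}(\R^3)$. Hence $\theta\mapsto f(\cdot/\theta)$ is differentiable in this space, with derivative $-x\cdot\nabla f$ at $\theta=1$. The same is true of $g$. From \eqref{dual}, \eqref{sys ie} and \eqref{E2} we obtain
\[
E'(1)=-5E(1)-\int_\Omega u\,(x\cdot\nabla f)\,dx-\int_\Omega v\,(x\cdot\nabla g)\,dx .
\]
As $u^{p+1}\in H^1_0(\Omega)\cap L^\infty(\Omega)$ and $\operatorname{div}(|x|^{-\sigma_2}x)=(3-\sigma_2)|x|^{-\sigma_2}$,
\[
\int_\Omega u\,(x\cdot\nabla f)\,dx=\Big(-\sigma_2-\frac{p(3-\sigma_2)}{p+1}\Big)E(1)=\Big(\frac{3-\sigma_2}{p+1}-3\Big)E(1).
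\]
The integral involving $g$ is computed in the same way. By \eqref{hyperbola},
\begin{equation}\label{pohozaev}
E'(1)=\Big(1-\frac{3-\sigma_1}{q+1}-\frac{3-\sigma_2}{p+1}\Big)E(1)\ge0 .
\end{equation}

\medskip
\noindent{\bf Step 2.} We show from \eqref{E1} that $E'(1)<0$. Let $D=-(X+1)G_\lambda$, which is continuous off the diagonal. We have $\kappa(\lambda)\ge0$, with equality only at $\lambda=\lambda^*>0$. So part (ii) or part (iii) of Theorem \ref{theorem1} applies and gives $D\ge0$. For $x\ne y$,
\begin{equation}\label{monotone}
\frac{d}{d\theta}\big(\theta\,G_\lambda(\theta x,\theta y)\big)=-D(\theta x,\theta y)\le0 .
\end{equation}
The function $D$ is not identically zero. Indeed, $|x|G_\lambda(x,0)$ tends to $1/(4\pi)$ at the origin and to $0$ at $\partial\Omega$, so it is not constant along rays. By \eqref{monotone} the difference quotients of the integrand in \eqref{E1} have one sign, and Fatou's lemma gives
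\[
-E'(1)=\lim_{\theta\uparrow1}\frac{E(\theta)-E(1)}{1-\theta}\ge\int_\Omega\int_\Omega D(x,y)f(x)g(y)\,dxdy>0 .
\]
This contradicts \eqref{pohozaev}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theorem2}]
There is no solution for $\lambda\ge\lambda_1$, and Lemma \ref{existence} provides one for $\lambda^*<\lambda<\lambda_1$. Place the origin at the center. If $u$ solves \eqref{bn}, then $(u,u)$ solves \eqref{sys} with $p=q=5$ and $\sigma_1=\sigma_2=0$. These exponents satisfy \eqref{hyperbola}, so Theorem \ref{non-existence} excludes $\lambda\le\lambda^*$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corollary1}]
Let the box be centered at the origin. By Lemma \ref{convex}(b) and \eqref{robin}, $\kappa(\lambda)=\phi_\lambda(0)$. The method of images gives
\[
Q_t(0,0)=\prod_{i=1}^3\sum_{j\in\mathbb Z}(-1)^je^{-j^2L_i^2/(4t)} .
\]
The two conditions in the corollary therefore say that $\lambda<\lambda_1$ and $\kappa(\lambda)<0$. Now apply Theorem \ref{theorem2}.
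\end{proof}

\section{Proof of Theorems \ref{theorem3} and \ref{theorem4}}\label{section4}

\begin{proof}[\bf Proof of Theorem \ref{theorem3}]
By Theorem \ref{non-existence}, it suffices to check that $\kappa(\lambda)^2\ge3\lambda$ for $0<\lambda\le\lambda^*/32$. Let $\rho$ be the inradius of $\Omega$. For each $z\in\Omega$, the domain lies in a half-space whose boundary is at distance at most $\rho$ from $z$. Comparison with the Green function of this half-space gives $\kappa(0)\ge1/(2\rho)$.

For a ball of radius $\rho$ and $\lambda=\pi^2/(4\rho^2)$, the Green function with pole at the center is $\cos(\sqrt\lambda\,r)/(4\pi r)$, so the Robin function vanishes there. By \eqref{bridge} and \eqref{robin}, enlarging the domain decreases the Robin function. Hence $\lambda^*\le\pi^2/(4\rho^2)$, and so $\kappa(0)^2\ge\lambda^*/\pi^2$.

Since $\kappa$ is concave and $\kappa(\lambda^*)=0$, we conclude that for $0<\lambda\le\lambda^*/32$,
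\[
\kappa(\lambda)^2\ge\Big(\frac{31}{32}\Big)^2\frac{\lambda^*}{\pi^2}>\frac{3\lambda^*}{32}\ge3\lambda .
\]
The strict inequality is $961>96\pi^2$.
\end{proof}

For Theorem \ref{theorem4} we find a ring-shaped minimizer in a thin truncated cone, and show that it survives as a local minimizer when the domain is thickened near the vertex. Local minimization among axially symmetric functions has been used by Passaseo \cite{Passaseo89} in contractible domains that are not star-shaped. For the critical equation in cones, see \cite{Egnell92}.

We shall use the following inequality, which is obtained in \cite{BN83} by symmetrization. For every bounded open set $\Omega\subset\R^3$ and every $u\in H^1_0(\Omega)$,
\begin{equation}\label{BNineq}
\|\nabla u\|_2^2\ge S\|u\|_6^2+\frac{\pi^2}{4}\Big(\frac{|B_1|}{|\Omega|}\Big)^{2/3}\|u\|_2^2 .
\end{equation}
By Lemma \ref{existence}, it implies $\lambda^*(\Omega)\ge\frac{\pi^2}4(|B_1|/|\Omega|)^{2/3}$ for Lipschitz domains.

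\begin{proof}[\bf Proof of Theorem \ref{theorem4}]
We may assume $\eta<1/2$. Fix a smooth radial function $\zeta$ with compact support in $\{1/4<|x|<1\}$ such that the functions $\zeta_j(x)=\zeta(2^jx)$ satisfy $\sum_{j\in\mathbb Z}\zeta_j^2=1$ for $x\ne0$. Then $\sum_j|\nabla\zeta_j|^2\le C_0|x|^{-2}$ for an absolute constant $C_0$. Set $\lambda=16(C_0+1)$, and choose $\alpha\in(0,1/4)$ so small that
\begin{equation}\label{alpha}
\lambda<\eta\,\frac{\pi^2}{4}(2\alpha)^{-2/3}.
\end{equation}
The truncated cone
\[
\Omega_0=\{x\in B_1:\ |x_3|<\alpha|x|\}
\]
has volume $\alpha|B_1|$. For each large integer $k$, choose a smooth even function $\rho_k:[-1,1]\to[1/k,1]$ with $\rho_k(s)=1$ for $|s|\le\alpha$ and $\rho_k(s)=1/k$ for $|s|\ge\alpha+1/k$. Let
\[
\Omega_k=\{0\}\cup\{x\ne0:\ |x|<\rho_k(x_3/|x|)\}.
\]
These domains are smooth, centrally symmetric and strictly star-shaped, and they contain $\Omega_0$. For large $k$ we have $|\Omega_k|\le2\alpha|B_1|$, so $\lambda<\eta\lambda^*(\Omega_k)$ by \eqref{alpha}. It remains to solve \eqref{bn} in $\Omega_k$ for some large $k$.

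For $k=0$ and for large $k$, let $V_k$ be the space of functions in $H^1_0(\Omega_k)$ that are invariant under rotations about the $x_3$-axis. By \eqref{BNineq} and \eqref{alpha},
\begin{equation}\label{coercive}
J(u):=\int(|\nabla u|^2-\lambda u^2)\,dx\ge\frac12\|\nabla u\|_2^2\qquad\text{for }u\in V_k .
\end{equation}
Define the positive numbers
\[
m=\inf_{V_0\setminus\{0\}}\frac{J(u)}{\|u\|_6^2},\qquad \ov m=\inf_{V_0\setminus\{0\}}\frac{\|\nabla u\|_2^2}{\|u\|_6^2}.
\]

\medskip
\noindent{\bf Step 1.} We show that $m<\ov m$. Let $u\in V_0$ be smooth with compact support in $\Omega_0$. The function $\zeta_ju$ is supported in $2^{-j}\Omega_0$, and $4^j\ge1/(16|x|^2)$ on its support. By scaling,
\[
\|\nabla(\zeta_ju)\|_2^2\ge m\|\zeta_ju\|_6^2+4^j\lambda\|\zeta_ju\|_2^2\ge m\|\zeta_j^2u^2\|_3+(C_0+1)\int\frac{\zeta_j^2u^2}{|x|^2}\,dx .
\]
Sum over $j$, using $\sum_j|\nabla(\zeta_ju)|^2=|\nabla u|^2+u^2\sum_j|\nabla\zeta_j|^2$ and the triangle inequality in $L^3$. This gives
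\begin{equation}\label{ims}
\|\nabla u\|_2^2\ge m\|u\|_6^2+\int\frac{u^2}{|x|^2}\,dx .
\end{equation}
Next write $u=|x|^{-1/2}w(t,s)$, where $t=\log|x|$ and $s=x_3/|x|\in(-\alpha,\alpha)$. Then
\begin{gather*}
\int u^6\,dx=2\pi\iint w^6\,dtds,\qquad\int\frac{u^2}{|x|^2}\,dx=2\pi\iint w^2\,dtds,\\
\int|\nabla u|^2\,dx=2\pi\iint\Big(w_t^2+(1-s^2)w_s^2+\frac{w^2}4\Big)\,dtds .
\end{gather*}
The planar Gagliardo--Nirenberg inequality $\|w\|_6^6\le C\|\nabla w\|_2^4\|w\|_2^2$ now yields
\[
\|u\|_6^6\le C_1\|\nabla u\|_2^4\int\frac{u^2}{|x|^2}\,dx .
\]
Applying this and \eqref{ims} along a minimizing sequence for $\ov m$, we get $\ov m\ge m+1/(C_1\ov m^2)$.

\medskip
\noindent{\bf Step 2.} We show that the set
\[
\mathcal M=\{u\in V_0:\ \|u\|_6=1,\ J(u)=m\}
\]
is non-empty and compact in $L^6$. Let $u_j\in V_0$ satisfy $\|u_j\|_6=1$ and $J(u_j)\to m$. Along a subsequence, $u_j\to u$ weakly in $V_0$, strongly in $L^2$ and almost everywhere, and $\|u_j-u\|_6^6\to\nu$. The Brezis--Lieb lemma \cite{BL83} gives $\|u\|_6^6=1-\nu$. Hence
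\[
m=J(u)+\lim_{j\to\infty}\|\nabla(u_j-u)\|_2^2\ge m(1-\nu)^{1/3}+\ov m\nu^{1/3}\ge m(1-\nu)+\ov m\nu .
\]
By Step 1, $\nu=0$. Thus the subsequence converges in $L^6$ to an element of $\mathcal M$.

\medskip
\noindent{\bf Step 3.} We introduce a modified problem that does not reward concentration at the origin. Fix $\beta\in(0,1)$ with $S\beta^{-2/3}>m$. By Step 2 there is $\delta>0$ such that
\begin{equation}\label{strict}
I(u):=\int_{B_\delta}u^6\,dx\ <\ \beta A(u),\qquad\text{where } A(u):=\int_{\R^3\setminus B_\delta}u^6\,dx,
\end{equation}
for every $u\in\mathcal M$. Define
\[
N(u)=A(u)+\min\{I(u),\beta A(u)\},\qquad m_k=\inf\{J(u):\ u\in V_k,\ N(u)=1\}.
\]
The functional $N$ is homogeneous of degree six, and $N(u)\le\|u\|_6^6$ with equality on $\mathcal M$. Therefore $m_0=m$ and $0<m_k\le m$. From now on, large $k$ is understood to satisfy $1/k<\min\{\delta,1/4\}$.

\medskip
\noindent{\bf Claim:} Let $u_j\in V_{k_j}$ and $N(u_j)=1$. Assume one of the following.
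\begin{enumerate}[(a)]
\item All $k_j$ are equal to a large integer $k$, and $J(u_j)\to m_k$.
\item $k_j\to\infty$ and $J(u_j)\le m$. In this case put $k=0$.
\end{enumerate}
Then a subsequence converges in $L^6$ to some $u\in V_k$ with $N(u)=1$ and $J(u)=m_k$.

\medskip
\noindent{\it Proof of the Claim:} By \eqref{coercive} we may assume that $u_j\to u$ weakly in $H^1_0(B_1)$, strongly in $L^2$ and almost everywhere, and that $\|u_j-u\|_6^6\to\nu$. In case (a), clearly $u\in V_k$. In case (b), $u=0$ almost everywhere outside $\Omega_0$. Since $\partial\Omega_0$ is Lipschitz away from the origin and a point has zero capacity, $u\in V_0$.

Outside $B_\delta$, all the $u_j$ vanish where $|x_3|>|x|/2$, so their supports stay away from the axis. Rellich's theorem in two variables then shows that $u_j\to u$ in $L^6(\R^3\setminus B_\delta)$. Thus $A(u_j)\to A(u)\le1$, and $I(u_j)\to I(u)+\nu$ by the Brezis--Lieb lemma. The number
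\[
\tau:=1-N(u)=\min\{I(u)+\nu,\beta A(u)\}-\min\{I(u),\beta A(u)\}
\]
therefore satisfies $0\le\tau\le\min\{\nu,\beta\}$. In both cases,
\[
m_k\ge J(u)+S\nu^{1/3}\ge m_k(1-\tau)^{1/3}+S\tau^{1/3}\ge m_k(1-\tau)+S\beta^{-2/3}\tau .
\]
Since $S\beta^{-2/3}>m_k$, we get $\tau=0$. Then $J(u)\ge m_k$, and the first inequality forces $\nu=0$ and $J(u)=m_k$. The Claim is proved.

\medskip
\noindent{\bf Step 4.} By case (a), for each large $k$ the infimum $m_k$ is attained by some $u_k$, which we may take to be non-negative. By case (b), a subsequence of $(u_k)$ converges in $L^6$ to some $u\in V_0$ with $J(u)=m$ and $\|u\|_6^6\ge N(u)=1$. The definition of $m$ forces $\|u\|_6=1$, so $u\in\mathcal M$.

It follows that \eqref{strict} holds for $u_k$ with arbitrarily large $k$. For such $k$ we have $N=\|\cdot\|_6^6$ near $u_k$, so $u_k$ is a local minimizer of $J(u)/\|u\|_6^2$ in $V_k$. Hence
\[
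-\Delta u_k=\lambda u_k+m_ku_k^5
\]
holds against test functions in $V_k$. By averaging over rotations, it holds against all test functions in $H^1_0(\Omega_k)$. The function $u_k$ is bounded by \cite{BK79} and positive by the strong maximum principle. Thus $m_k^{1/4}u_k$ solves \eqref{bn} in $\Omega_k$.
\end{proof}

\end{document}
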